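\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bB}{\mathbf B}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\F}{\mathtt F}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\oin}{\omega^{\rm in}}
\newcommand{\orad}{\omega^{\rm rad}}

\title[Corners on Supersonic Vortex Sheets]{Formation of Corners on Supersonic Compressible Vortex Sheets}
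\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rectilinear supersonic vortex sheets in two dimensions are linearly stable, and they are nonlinearly stable for short times. Artola and Majda predicted in 1987, by formal asymptotics, that they nevertheless break down by forming kinks. Exact solutions which do so are constructed here. For the isentropic Euler equations and every Mach number $M>\sqrt2$, a smooth sound wave of arbitrarily small size $\delta$, initially far from an essentially flat sheet, can produce on it a corner of angle $\delta^{1/2}$ at time $\delta^{-1/2}$. Below an explicit second critical Mach number, the corner is the first singularity of the entire flow. Above it, the corner is reached within a domain of determinacy of the data. In an explicit part of the supersonic zone of elastodynamics, corners are also shown to form from compactly supported data that are small in every Sobolev norm. The proof rests on a family of exact solutions in which two non-planar simple waves are joined along a sheet governed by the Burgers equation.
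\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vortex sheet is a material interface along which two parts of a fluid slip past one another. In an incompressible fluid it is destroyed by the Kelvin--Helmholtz instability. In a two-dimensional compressible fluid this instability disappears when the slip is fast enough, and it is natural to ask whether such a sheet then stays smooth. We show that it need not.

We consider the isentropic equations of elastodynamics in the plane,
\begin{equation}\label{elastic}
\begin{split}
&\rho_t+\Dv(\rho\bu)=0,\\
&(\rho\bu)_t+\Dv(\rho\bu\otimes\bu)+\nabla p(\rho)=\Dv(\rho\F\F^\top),\\
&\F_t+\bu\cdot\nabla\F=\nabla\bu\,\F,
\end{split}
\end{equation}
for the density $\rho$, the velocity $\bu$ and the deformation gradient $\F$. The Euler equations are the case $\F=0$.

Let us first recall what is known. For Euler flows, Miles \cite{Mi} found that growing modes are absent when the Mach number exceeds $\sqrt2$. In this range Coulombel--Secchi \cite{CS1,CS2} proved linear estimates with a loss of one derivative, and nonlinear stability locally in time; see \cite{MTW} for nonisentropic flows. For \eqref{elastic}, Chen--Hu--Wang \cite{CHW1} determined the linearly stable rectilinear sheets, which form a supersonic and a subsonic zone. Variable coefficients, the local nonlinear theory and three-dimensional flows were treated in \cite{CHW2,CHWWY,CHWY}.

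The behavior for longer times is much less understood. Artola--Majda \cite{AM1,AM2} observed that a sound wave of amplitude $\eps^2$ and wavelength $\eps$, arriving at a resonant angle, should excite a response of amplitude $\eps$ in unit time. They derived formally a Hamilton--Jacobi equation for the front, whose solutions develop kinks. In \cite{AM3} they constructed traveling waves that contain a kink from the start, bracketed by a shock and a rarefaction. These works are the reason, recalled in \cite{CHW1}, why supersonic sheets are not expected to exist globally. The formal analysis was recently extended to nonisentropic flows by Li--Xu \cite{LX}. On the rigorous side, amplification was justified for semilinear problems in \cite{CGW}, and approximate solutions of quasilinear problems were constructed by Coulombel--Williams \cite{CW}; the obstacles to estimates uniform in $\eps$ are analyzed in \cite{W,Ki}. These results concern times before breaking. The multidimensional theory of singularity formation, for instance \cite{Si,LS}, concerns flows without an interface. To our knowledge, the front of a smooth supersonic vortex sheet has not previously been shown to become singular.

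We prove two results. Theorem \ref{thm1} gives arbitrarily small $C_c^\infty$ perturbations of a supersonic sheet of \eqref{elastic} whose first singularity is a corner of the front. Theorem \ref{thm2} realizes the whole scenario of Artola and Majda for Euler flows, in their scaling, from the flat sheet to the corner.

There are two difficulties. First, the estimates of \cite{CS1,CHW2} need two bounded derivatives of the background, so they deteriorate too quickly to follow a solution into the corner. We get around this by solving the free boundary problem exactly near the corner. Second, on the time scale of the amplification these estimates allow errors to grow faster than any power of $1/\eps$. We therefore construct an approximate solution whose error is exponentially small, by solving the equations sideways, starting from the sheet, in a Gevrey class.

Section \ref{sec_form} states the results. Section \ref{sec_exact} constructs the exact solutions and proves Theorem \ref{thm1}. Section \ref{sec_lin} treats the linearized problem, and Section \ref{sec_corr} shows that exponentially small errors can be removed. The approximate solution is built in Section \ref{sec_app}, and Theorem \ref{thm2} is proved in Section \ref{sec_proof}.

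\section{Formulation of the Problem and Main Results}\label{sec_form}

\subsection{Governing equations}
We assume that $p$ is real analytic with $p'>0$ and $p''\ge0$, and we put
\[
c=\sqrt{p'(\rho)},\qquad k=\rho c'(\rho)/c\ge0 .
\]
For a polytropic gas the adiabatic exponent is $2k+1$. By a \emph{vortex sheet} we mean a $C^\infty$ front $y=f(t,x)$ together with solutions $U^\pm=(\rho^\pm,\bu^\pm,\F^\pm)$ of \eqref{elastic} that are $C^\infty$ in $\pm(y-f)\ge0$. The columns of $\F$ must satisfy $\Dv(\rho\F_j)=0$, and on the front
\begin{equation}\label{jump}
\rho^+=\rho^-,\qquad \bu^\pm\cdot(-f_x,1)=f_t,\qquad \F_j^\pm\cdot(-f_x,1)=0 .
\end{equation}
We perturb the rectilinear sheets of \cite{CHW1}, in units where $c(1)=1$:
\[
f=0,\qquad \mathring\rho=1,\qquad \mathring\bu^\pm=(\mathring u_\pm,0),\qquad
\mathring\F^\pm=\pm\begin{pmatrix}F_{11}&F_{12}\\0&0\end{pmatrix}.
\]
Let $M=(\mathring u_+-\mathring u_-)/2>0$ and $\mathring b=(F_{11}^2+F_{12}^2)^{1/2}\ge0$. Throughout the paper the state lies in the linearly stable supersonic zone
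\begin{equation}\label{super}
M^2>2+\mathring b^2 .
\end{equation}

\subsection{Mach angles}
For $\mu_+\in[\pi/4,\pi/2)$ set
\[
\mu_-=\frac\pi2-\mu_+,\qquad s_\pm=\sin\mu_\pm,\qquad Q_\pm=\big(\mathring b^2+s_\pm^{-2}\big)^{1/2}.
\]
The function $s^3(1+\mathring b^2s^2)^{1/2}$ is increasing, so
\begin{equation}\label{nondeg}
Q_+s_+^4>Q_-s_-^4\qquad\text{for }\mu_+>\pi/4 .
\end{equation}
This inequality says that $Q_++Q_-$ has a positive derivative in $\mu_+$. By \eqref{super} there is thus a unique $\mu_+>\pi/4$ with $Q_++Q_-=2M$. We fix it, and use the Galilean frame in which $\mathring u_\pm=\pm Q_\pm$. With $k=k(1)$, define
\begin{equation}\label{beta}
\beta_\pm=\frac{s_\mp}{s_\pm}\cdot\frac{Q_\pm s_\pm^2\,(k+s_\mp^2-s_\pm^2)+(k+1)\,Q_\mp s_\mp^2}{k+s_+^4+s_-^4}.
\end{equation}
We shall see that at distance $|y|$ from the sheet, the radiated waves break later than the sheet by the time $\beta_\pm|y|$.

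Clearly $\beta_->0$. Also $\beta_+>0$ in the whole zone \eqref{super} if $k\ge1$, and near its boundary for every $k$. For Euler flows $Q_\pm=1/s_\pm$, and then
\[
-\beta_+\le\frac{s_-(s_+^2-s_-^2)}{s_+^4+s_-^4}<1,\qquad
\beta_+>0\iff k>\frac{s_+^3-s_-^3}{s_++s_-}-s_+s_- .
\]
The last expression increases with $M$ from $-1/2$ to $1$. So for Euler flows $\beta_+>0$ exactly when $\sqrt2<M<M_*(k)$, for some $M_*(k)\le\infty$. For air, $k=1/5$ and $M_*\approx1.84$.

\subsection{Main results and methodology}
For $t_*>0$ and $0\le\beta<1$ let
\[
\mathcal D(t_*,\beta)=\{(t,x,y):\ t\ge0,\ t+\beta|y-f(t,x)|<t_*\}.
\]
For $\beta=0$ this is the whole slab $0\le t<t_*$. We say that a family of vortex sheets in this region \emph{forms a corner of size $\eps$} if the following hold, with constants independent of $\eps$.
\begin{itemize}
\item $|U^\pm-\mathring U^\pm|\le C\eps$, and $f$ is Lipschitz up to $t=t_*$.
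\item $f$ and $U^\pm$ extend smoothly to the closures of their domains, except at one point $(t_*,x_*,f(t_*,x_*))$.
\item $\sup_x|f_{xx}|\simeq(t_*-t)^{-1}$ for $t$ near $t_*$, and
\[
|f_x(t_*,x_*+0)-f_x(t_*,x_*-0)|\simeq\eps .
\]
\end{itemize}

\begin{Theorem}\label{thm1}
Assume \eqref{super} and $\beta_+>0$. There is $T_0>0$ such that, for all small $\eps>0$, system \eqref{elastic} has a vortex sheet in $[0,T_0/\eps)\times\R^2$ which forms a corner of size $\eps$. Its initial perturbation $(U^\pm-\mathring U^\pm,f)|_{t=0}$ has compact support and is $O(\eps^{1/2})$ in $H^m$ for every $m$.
\end{Theorem}

\begin{Theorem}\label{thm2}
Consider the Euler equations with $x\in\TT=\R/\mathbb Z$, and let $M>\sqrt2$ be arbitrary. Put $\beta_*=0$ if $M<M_*$, and otherwise fix $\beta_*\in(-\beta_+,1)$. For all small $\eps>0$ there are smooth initial data $(U_0^\pm,f_0)$ on $\TT\times\R$ with the following properties.

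(1) The data are irrotational on each side and equal $\mathring U^\pm$ for $|y|\ge9/\eps$. There is $c_*>0$ such that for all $m$ and $j$,
\[
\|U_0^\pm-\mathring U^\pm\|_{C^m}\le C_m\eps^2,\qquad
\|f_0\|_{C^m}+\|U_0^\pm-\mathring U^\pm\|_{C^m(|y|\le c_*/\eps)}\le C_{m,j}\,\eps^j .
\]

(2) There is a vortex sheet in $\mathcal D(1/\eps,\beta_*)$ with these data, and it forms a corner of size $\eps$.

(3) No vortex sheet with these data is smooth on $[0,1/\eps]\times\TT\times\R$.
\end{Theorem}

\begin{Remark}
With $\delta=\eps^2$, data of size $\delta$ produce a response of size $\delta^{1/2}$ and have lifespan at most $\delta^{-1/2}$. After a dilation by $\eps$, the data have amplitude $\eps^2$ and wavelength $\eps$, and the corner appears at time $1$. This is the scaling of \cite{AM1}. The singularity is caused by the sheet: the data are $O(\eps^{3/2})$ in $H^m$, and a perturbation of this size of a single constant state stays smooth for a time at least of order $\eps^{-3/2}$.
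\end{Remark}

\begin{Remark}
For $M\ge M_*$ we do not exclude singularities outside $\mathcal D(1/\eps,\beta_*)$ at earlier times. The data in both theorems are specially constructed. We do not prove that the singularity is stable under perturbation of the data, and we do not continue the flow past it.
\end{Remark}

The idea of the proof is the following. A steady Mach wave with Mach angle $\mu$ turns the flow by $d\theta=\frac12\sin2\mu\;d\log\rho$. Two such waves can therefore be attached to the two sides of a sheet when $\mu_++\mu_-=\pi/2$. This relation singles out a moving frame, which changes as the state changes. We let each point of the sheet move with its own frame and carry its two Mach lines along. The result turns out to be an exact solution, which we call a \emph{kink mode}, and its front obeys the Burgers equation. Theorem \ref{thm1} follows by cutting off a kink mode far from the sheet.

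For Theorem \ref{thm2} we raise the amplitude of a kink mode slowly from $0$ to $\eps$. This creates errors of size $\eps^2$ on the sheet. We cancel them by solving the equations with the distance to the sheet as the evolution variable, and this produces the incident wave. The lateral Cauchy problem is ill-posed, but it is hyperbolic on periodic functions of low temporal frequency, and for slowly varying Gevrey functions the other frequencies are exponentially small. The remaining error is removed by solving backward in time, which leaves the exact solution near the corner untouched. Constructing singular solutions backward in time is a familiar device; see for example \cite{Me}.

\section{Exact Kink Modes}\label{sec_exact}

We look for solutions with $\F^\pm=\pm\bB^\pm\otimes(F_{11},F_{12})/\mathring b$, taking $\F=0$ and $\bB=0$ if $\mathring b=0$. With $\ell=\log\rho$ and $D_t=\p_t+\bu\cdot\nabla$, it suffices to solve
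\begin{equation}\label{reduced}
D_t\ell+\Dv\bu=0,\qquad D_t\bu+c^2\nabla\ell=\bB\cdot\nabla\bB,\qquad D_t\bB=\bB\cdot\nabla\bu,
\end{equation}
together with $\Dv(\rho\bB)=0$. This system is symmetrized by $\operatorname{diag}(c^2,I,I)$, and it transports $\rho^{-1}\Dv(\rho\bB)$. Simple waves whose level planes are not parallel are classical in gas dynamics; see \cite{PSY}. The point here is to join two of them along a free boundary.

\subsection{The curves of states}
Consider variables $(\ell,\theta,\bw,q_\pm,b_\pm)$, with $\bw\in\R^2$, near the \emph{planar point} $(0,0,0,\pm Q_\pm,\mathring b)$. In this section $k$, $\mu_\pm$ and $s_\pm$ are functions of these variables. We set
\begin{gather*}
\be=(\cos\theta,\sin\theta),\qquad \be^\perp=(-\sin\theta,\cos\theta),\qquad \bu^\pm=\bw+q_\pm\be,\qquad \bB^\pm=b_\pm\be,\\
s_\pm=\sin\mu_\pm=\frac{c}{(q_\pm^2-b_\pm^2)^{1/2}},\qquad
\bn_\pm=-s_\pm\be+\cos\mu_\pm\,\be^\perp,\qquad \kappa_\pm=\cot(\theta+\mu_\pm).
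\end{gather*}
Define an analytic vector field by
\begin{equation}\label{ode}
\begin{gathered}
\bw'=\be,\qquad \ell'=-\frac{q_+s_+^4+q_-s_-^4}{c^2(k+s_+^4+s_-^4)},\qquad \theta'=s_+s_-\ell',\\
q_\pm'=-q_\pm s_\pm^2\ell'-1,\qquad b_\pm'=-b_\pm s_\pm^2\ell' .
\end{gathered}
\end{equation}

\begin{Lemma}\label{curve}
The field \eqref{ode} is tangent to the hypersurface $\mathcal S=\{\mu_++\mu_-=\pi/2\}$. On $\mathcal S$,
\begin{equation}\label{polar}
(\bu^\pm)'=q_\pm s_\pm\ell'\,\bn_\pm,\qquad (\bB^\pm)'=b_\pm s_\pm\ell'\,\bn_\pm .
\end{equation}
At the planar point, $\theta'\ne0$ and $\kappa_\pm'=\mp\beta_\pm$.
\end{Lemma}

\begin{proof}
Differentiating $q_\pm^2-b_\pm^2=c^2/s_\pm^2$ gives
\[
\mu_\pm'=\tan\mu_\pm\,\big[(k+s_\pm^2)\ell'+q_\pm s_\pm^2/c^2\big].
\]
On $\mathcal S$ we have $\cos\mu_\pm=s_\mp$. Hence
\[
s_+s_-(\mu_++\mu_-)'=(k+s_+^4+s_-^4)\ell'+(q_+s_+^4+q_-s_-^4)/c^2=0 .
\]
Formula \eqref{polar} follows from $\be'=\theta'\be^\perp$, and $\theta'\ne0$ is \eqref{nondeg}. Finally, at the planar point,
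\[
\kappa_\pm'=-\frac{(\theta+\mu_\pm)'}{s_\pm^2}=-\frac{(k+1)\ell'\pm Q_\pm s_\pm^2}{s_+s_-}.
\]
Insert the value of $\ell'$ and use $k+s_+^4+s_-^4-(k+1)s_\pm^2=s_\mp^2(k+s_\mp^2-s_\pm^2)$ to obtain \eqref{beta}.
\end{proof}

\subsection{Construction of the solution}
Take an integral curve in $\mathcal S$ near the planar point, and parametrize it by $\sigma=w_1$. Let $\sigma_0(a)$ be a small smooth function of a label $a\in\R$, and evaluate all state variables at $\sigma=\sigma_0(a)$. We define the sheet as the curve
\[
X(t,a)=\Big(a,\ \int_{-1/2}^a\tan\theta\,da\Big)+t\,\bw,\qquad\text{so that}\qquad
\p_aX=(1+t\sigma_0')(1,\tan\theta).
\]
We assign the state $(\ell,\bu^\pm,\bB^\pm)$ to the half-line $X+h(\kappa_\pm,1)$, $\pm h\ge0$. Thus the label of a point $(t,x,y)$ solves
\begin{equation}\label{label}
x=X_1(t,a)+\kappa_\pm\,\big(y-X_2(t,a)\big).
\end{equation}
With $h=y-X_2$, the $a$-derivative of the right side is
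\begin{equation}\label{J}
J_\pm=(1-\kappa_\pm\tan\theta)\Big(1+\sigma_0'(a)\,\big(t\mp\tilde\beta_\pm h\big)\Big),\qquad
\tilde\beta_\pm=\mp\frac{d\kappa_\pm/d\sigma}{1-\kappa_\pm\tan\theta}.
\end{equation}

\begin{Lemma}\label{exact}
Wherever $J_\pm\neq0$, these functions solve \eqref{reduced} and $\Dv(\rho\bB)=0$, and they satisfy \eqref{jump} on the sheet.
\end{Lemma}

\begin{proof}
We drop the sign $\pm$. A level set of $a$ is a line with normal $\bn$ moving with velocity $\bw$, so $(\p_t,\nabla)a$ is a multiple of $(-\bw\cdot\bn,\bn)$. Since $(\bu-\bw)\cdot\bn=-qs$ and $\bB\cdot\bn=-bs$, the four equations become
\[
qs\ell'=\bn\cdot\bu',\qquad qs\,\bu'-bs\,\bB'=c^2\ell'\bn,\qquad q\bB'=b\bu',\qquad bs\ell'=\bn\cdot\bB' .
\]
They follow from \eqref{polar} and $(q^2-b^2)s^2=c^2$. On the sheet both sides have the same label, hence the same density. The sheet has tangent $\be$ and normal velocity $\bw\cdot\be^\perp=\bu^\pm\cdot\be^\perp$, and $\bB^\pm$ is parallel to $\be$.
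\end{proof}

Note that on the sheet $\sigma_t+\sigma\sigma_x=0$ and $f_x=\tan\theta(\sigma)$.

Fix an odd function $g\in C_c^\infty(-\frac12,\frac12)$ and a small $a_0>0$ such that
\begin{equation}\label{profile}
g'=-1\ \text{ on }[-a_0,a_0],\qquad -1<g'\le\frac1{20(1+|\beta_+|+|\beta_-|)}\ \text{ elsewhere}.
\end{equation}
It can be chosen in any Gevrey class of order greater than one.

\begin{Proposition}\label{corner}
Suppose that the curve passes within $O(\eps^2)$ of the planar point, that $\sigma_0=O(\eps)$, and that $\sigma_0/\eps$ satisfies \eqref{profile}. Let $0\le\beta<1$ and $\beta>-\beta_+$. For small $\eps$, the construction gives a vortex sheet in $\mathcal D(1/\eps,\beta)\cap\{|y|\le4/\eps\}$ which forms a corner of size $\eps$. The same holds on $\TT$ if $\sigma_0$ and $X_2(0,\cdot)$ are periodic.
\end{Proposition}

\begin{proof}
For $0\le t\le1/\eps$ we have $1+t\sigma_0'\ge0$, so the sheet is a graph with slope $O(\eps)$. Hence $h=(1+O(\eps))(y-f(t,x))$ at every root $a$ of \eqref{label}. Also $\tilde\beta_\pm=\beta_\pm+O(\eps)$. In the closure of the region this gives
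\[
-5(1+|\beta_\pm|)\le\eps\big(t-\tilde\beta_\pm|h|\big)\le1,
\]
with equality on the right only if $t=1/\eps$ and $h=0$. By \eqref{J} and \eqref{profile}, $J_\pm>0$ at every root unless $t=1/\eps$, $h=0$ and $|a|\le a_0$. These exceptional values describe a single point, because $\p_aX=0$ there.

The right side of \eqref{label} tends to $\pm\infty$ with $a$. So at every other point the root is unique, and it is smooth by the implicit function theorem. The one-sided slopes at the exceptional point are $\tan\theta(\sigma_0(\pm a_0))$. They differ by $2a_0|\theta'|\eps+O(\eps^2)$. The curvature bound follows from
\[
f_{xx}=\frac{d\tan\theta}{d\sigma}\cdot\frac{\sigma_0'}{1+t\sigma_0'} .\qedhere
\]
\end{proof}

We shall use the variables
\[
T=\eps t,\qquad Y=\eps y,\qquad \vartheta=x-\mathring\kappa_\pm y,
\]
where $\mathring\kappa_\pm$ is the planar value of $\kappa_\pm$. Under the assumptions above $w_2=O(\eps^2)$, and for bounded $(T,Y)$ equation \eqref{label} reads
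\begin{equation}\label{slow}
\vartheta=a+\eps^{-1}\sigma_0(a)\,(T\mp\beta_\pm Y)+O(\eps).
\end{equation}
The right side is as regular in $(\eps,T,Y,a)$, up to $\eps=0$, as the curve and $\sigma_0/\eps$ are in $(\eps,a)$.

\subsection{Proof of Theorem \ref{thm1}}
Use the curve through the planar point, and $\sigma_0=\eps(g+\lambda_\eps g_1)$ with $g_1\in C_c^\infty(1,2)$ and $\int g_1=1$. Since $\int g=0$ and $\theta'\ne0$, there is $\lambda_\eps=O(\eps)$ for which $\int\tan\theta\,da=0$. The kink mode then equals the rectilinear sheet for $\vartheta\notin[-\frac12,2]$. Proposition \ref{corner} applies with $\beta=0$.

Write $\rho\bB=(\Theta_y,-\Theta_x)$ with $\Theta=0$ on the sheet. Then $\Theta-\mathring by$ also vanishes for $\vartheta\notin[-\frac12,2]$. By \eqref{slow}, the perturbations of $\ell$, $\bu$ and $\Theta$ are $\eps$ times functions of $(T,Y,\vartheta)$ with bounded derivatives of all orders. This holds uniformly on $\{0\le T\le1,\ 1\le|Y|\le3\}$, and on $\{T=1-T_0,\ |Y|\le3\}$ for each $T_0\in(0,1)$.

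At time $T=1-T_0$, multiply these three perturbations by a cutoff in $\pm Y$ which is supported in $(1,3)$ and equals $1$ on $[\frac32,2]$. For each sign this gives data on $\R^2$ with $\Dv(\rho\bB)=0$. Write \eqref{reduced} as $U_t+A_1U_x+A_2U_y=0$. Following \cite{JMR}, we seek the solution as $U=\mathring U^\pm+\eps V(T,Y,\vartheta)$, where
\[
V_T+A_2(\mathring U^\pm+\eps V)V_Y+\eps^{-1}(A_1-\mathring\kappa_\pm A_2)(\mathring U^\pm+\eps V)V_\vartheta=0 .
\]
Every derivative that falls on a coefficient or on the symmetrizer produces a factor $\eps$. The usual $H^m$ estimates are therefore uniform in $\eps$. The data are bounded in $H^m$ independently of $T_0$, so for a fixed small $T_0\le1/20$ the solution is smooth and bounded up to $T=1$.

The propagation speed in $y$ is less than $2$, so this solution agrees with the kink mode near $\pm Y=7/4$. We use the kink mode for $|Y|\le7/4$ and the new solutions for $|Y|\ge7/4$, and move the origin of time to $T=1-T_0$. The initial perturbation is $O(\eps)$ in $C^m$ and is supported in a set of area $O(1/\eps)$. This proves the theorem. \qed

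\section{The Linearized Problem}\label{sec_lin}

From now on $\F=0$, the flows are periodic in $x$, and $\mu_\pm$ denote the planar values. Thus $\mathring u_\pm=\pm1/\sin\mu_\pm$.

\subsection{Potential flow}
Let $\bu=\nabla\Phi$, and define $\rho$ by $\int_1^\rho c^2\rho^{-1}d\rho=-\Phi_t-\frac12|\nabla\Phi|^2$. We obtain a vortex sheet if
\begin{gather}
\cN(\Phi):=c^2\Delta\Phi-\Phi_{tt}-2\bu\cdot\nabla\Phi_t-(\bu\otimes\bu):\nabla^2\Phi=0\quad\text{on each side},\label{pot}\\
\pm(\Phi^\pm_y-f_x\Phi_x^\pm-f_t)=0,\qquad \big[\Phi_t+\tfrac12|\nabla\Phi|^2\big]=0\quad\text{on }y=f.\label{potbc}
\end{gather}
The planar potentials are $\mathring\Phi^\pm=\mathring u_\pm x-\mathring u_\pm^2t/2$. We flatten the front by
\[
y=\pm z+\chi_0(z)f(t,x),\qquad z\ge0,
\]
where $\chi_0=1$ near $0$ and $\chi_0=0$ for $z\ge1$. Let $\psi_\pm$ be $\Phi^\pm-\mathring\Phi^\pm$ in the variables $(t,x,z)$, and let $\cU=(\psi_+,\psi_-,f)$. We denote by $\cN_\pm(\cU)$ the left side of \eqref{pot} in these variables, and by $\cF(\cU)$ the collection of all left sides of \eqref{pot}--\eqref{potbc}. We write $\p=(\p_t,\p_x,\p_z)$.

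Given a variation $(\dot\psi_\pm,\varphi)$, let $v_\pm=\dot\psi_\pm-\chi_0\varphi\,\Phi_y^\pm$ be Alinhac's good unknown \cite{Al}. It is the variation of $\Phi^\pm$ at a fixed physical point. Hence the variation of $\cN_\pm$ is a second order operator applied to $v_\pm$, plus $\chi_0\varphi\,\p_y\cN(\Phi^\pm)$. We divide by the coefficient of $\p_z^2$ and take linear combinations of the boundary rows. The linearized problem becomes
\begin{equation}\label{lin}
\begin{cases}
P_\pm v_\pm+e_\pm\varphi=F_\pm,&z>0,\\
(\p_zv_+,\p_zv_-,0)^\top+BV=G,&z=0,
\end{cases}
\qquad V=(v_+,v_-,\varphi)^\top|_{z=0}.
\end{equation}
Here $P_\pm$ has order two and its coefficient of $\p_z^2$ is $1$, while $B$ is tangential of order one. At the planar state $e_\pm=0$, and with $D_\pm=\p_t+\mathring u_\pm\p_x$,
\[
P_\pm=\p_z^2+\p_x^2-D_\pm^2,\qquad
B=\begin{pmatrix}0&0&-D_+\\0&0&D_-\\D_+&-D_-&0\end{pmatrix}.
\]

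Replace $(\p_t,\p_x)$ by $(\tau,i\eta)$, where $\tau=\gamma+i\delta$, and put $\Lambda=(|\tau|^2+\eta^2)^{1/2}$. Let $\omega_\pm$ be the square root of $D_\pm^2+\eta^2$ with $\Re\omega_\pm\ge\gamma$, extended continuously to $\gamma=0$. The matrix $\mathring{\mathcal M}=B-\operatorname{diag}(\omega_+,\omega_-,0)$ has determinant
\begin{equation}\label{lop}
-(\omega_+D_-^2+\omega_-D_+^2)=-(\omega_++\omega_-)(\omega_+\omega_--\eta^2).
\end{equation}
We use the following fact from \cite{CS1}; see also \cite[Section 5]{CHW1}.

\emph{For $M>\sqrt2$, the function \eqref{lop} has six zeros $\zeta_1,\dots,\zeta_6$ on the hemisphere $\{\Lambda=1,\ \gamma\ge0\}$. They lie on $\gamma=0$, they are simple in $\tau$, and at each of them $\omega_+$ and $\omega_-$ are nonzero and purely imaginary.}

\subsection{Energy estimates}
We need an estimate of the type proved in \cite{C,CS1}, with an explicit condition on the time interval. The proof follows the strategy of those papers.

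Let $\|\cdot\|$ and $|\cdot|$ be the $L^2$ norms in $z>0$ and on $z=0$, over all $t\in\R$ and with weight $e^{-\gamma t}$. For $v=(v_+,v_-)$ set
\[
N^2=\gamma\big(\|\Lambda v\|^2+\|\p_zv\|^2\big)+|\Lambda V|^2+|\p_zv|^2 .
\]

\begin{Proposition}\label{linest}
There are $n$ and $\delta_0>0$, depending only on $M$, with the following property. Suppose that the principal coefficients of \eqref{lin} differ from the planar ones by real functions $\mathbf a$ which vanish for $t$ outside an interval $I$ with $|I|\ge1$, and that
\begin{equation}\label{small}
\|\mathbf a\|_{C^n}+|I|\,\|\p\mathbf a\|_{L^\infty}\le\delta_0 .
\end{equation}
Suppose that $K$ bounds the lower order coefficients in $C^n$, and bounds $e_\pm$ in $L^2_z(C^n)$. Then for $\gamma\ge\gamma(K)$,
\begin{equation}\label{basic}
N\le C_K\big(\gamma^{-3/2}\|\Lambda F\|+\gamma^{-1}|\Lambda G|\big).
\end{equation}
The constants do not depend on the period in $x$. The unknowns may be vector valued, with the same scalar principal coefficients. The lower order terms may be matrices of tangential pseudodifferential operators of the corresponding orders.
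\end{Proposition}

\begin{proof}
We conjugate by $e^{-\gamma t}$ and use the Weyl calculus in $(t,x)$ for the symbol classes $S^m$ defined by the weight $\Lambda$. The composition formula and the sharp G\aa rding and Fefferman--Phong inequalities \cite[Sections 18.5--18.6]{H} hold uniformly in $\gamma\ge1$. They involve finitely many derivatives, which fixes $n$. They hold for periodic functions with the constants of $\R^2$, as one sees by inserting a slowly varying cutoff.

Put
\[
E=\gamma^{-3/2}\|\Lambda F\|+\gamma^{-1}|\Lambda G|+\gamma^{-1}N .
\]
It suffices to show $N\le C_KE$. We may absorb $e_\pm\varphi$ into $F_\pm$. In Steps 1 and 2 we may also drop the lower order terms, since they contribute at most $C_KE$ to $\gamma^{-1/2}\|F\|+|G|$. Constants $C$ depend only on $M$, while $C_K$ may depend on $K$ and on the cutoffs. We omit $\pm$ when working on one side.

Let $\oin$ and $\orad$ be the roots in $\p_z$ of the principal symbol of $P$ which reduce to $\omega$ and $-\omega$ when $\mathbf a=0$. They describe incident and radiated waves. The covectors $(\gamma,0,r)$ with $|r|\le\gamma/2$ are timelike, so no root has real part $r$. Hence $\Re\oin\ge\gamma/2$. When a symbol is needed only in a cone, we extend it outside so as to preserve such lower bounds.

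\smallskip
\emph{Step 1. For each $\varkappa>0$, if $\delta_0$ is small enough,}
\begin{equation}\label{DN}
|(\p_z+\omega)v|\le\varkappa N+C_KE .
\end{equation}
Let $0\le\Xi_0\le1$ be a multiplier of degree zero which equals $1$ where $|\omega|\le\nu\Lambda$ and $0$ where $|\omega|\ge2\nu\Lambda$. On its support $\gamma\le2\nu\Lambda$. Both $u=\Xi_0v$ and $u=(1-\Xi_0)v$ satisfy $\gamma^{-1/2}\|Pu\|\le C_KE$.

For $u=\Xi_0v$, multiply $Pu$ by $\gamma\bar u$ and by $\p_z\bar u$, and integrate by parts. Since $\mathbf a$ is real and $|\Im\omega^2|\le C\gamma\Lambda$, we get
\begin{align*}
\gamma\|\p_zu\|^2&\le C(\nu+\delta_0)N^2+C_KEN,\\
|\p_zu|^2&\le C(\nu^2+\delta_0)N^2+C\gamma^{1/2}\|\p_zu\|N+C_KEN .
\end{align*}
So $|\p_zu|+|\omega u|\le\frac\varkappa2N+C_KE$ for small $\nu$ and $\delta_0$. Fix such a $\nu$.

On the support of $1-\Xi_0$ the roots are smooth symbols if $\delta_0$ is small. For $u=(1-\Xi_0)v$, the function $w=(\p_z-\Op\orad)u$ satisfies $\gamma^{-1/2}\|(\p_z-\Op\oin)w\|\le C_KE$. Multiplying by $\bar w$ and using the sharp G\aa rding inequality gives $|w|\le C_KE$. Since $|(\Op\orad+\omega)u|\le C_\nu\delta_0N+C_KE$, \eqref{DN} follows.

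\smallskip
\emph{Step 2. Away from the zeros.} Let $\mathsf d_j$ be the squared distance from $(\gamma,\delta,\eta)/\Lambda$ to $\zeta_j$. Fix $\mathsf d_0>0$, small depending only on $M$. Let $\Xi_j$ be a multiplier of degree zero, supported in $\{\mathsf d_j<\mathsf d_0\}$ and equal to $1$ near $\zeta_j$. By \eqref{DN} and the boundary condition, $|\mathring{\mathcal M}V|\le C(\varkappa+\delta_0)N+C_KE$. Hence
\begin{equation}\label{away}
\Big|\Lambda\Big(1-\sum_{j=1}^6\Xi_j\Big)V\Big|\le C(\varkappa+\delta_0)N+C_KE .
\end{equation}
The standard energy identity, with multiplier $D_\pm\bar v_\pm$, bounds the interior part of $N$ by its boundary part and $C_KE$. Using the boundary condition for $\p_zv$, we get
\begin{equation}\label{energy}
N\le C|\Lambda V|+C_KE .
\end{equation}

\smallskip
\emph{Step 3. Near a zero, the incident wave gains a derivative.} Fix $j$ and work in the cone $\{\mathsf d_j<4\mathsf d_0\}$. There the roots are distinct, and they are purely imaginary for $\gamma=0$. Thus $\Re\oin\in\gamma S^0$. By the Cauchy--Riemann equations, $\xi=\Im\oin$ satisfies $\p_\delta\xi=\p_\gamma\Re\oin\ge1/4$. Adding symbols of order zero to the roots, we can factor
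\[
P=(\p_z-\Omega^{\rm in})(\p_z-\Omega^{\rm rad})+\mathcal R,
\]
where $\mathcal R$ is tangential and has order zero in the cone. Indeed, the coefficient of $\p_z$ determines $\Omega^{\rm in}+\Omega^{\rm rad}$, and the remaining term of order one is removed by a division by $\oin-\orad$. Put $w=(\p_z-\Omega^{\rm rad})v$, so that $\gamma\|w\|^2+|w|^2\le C_KN^2$.

Let $\chi$ be nonincreasing, equal to $1$ below $2\mathsf d_0$ and to $0$ above $3\mathsf d_0$. Let $C_1$ be a large constant. By \eqref{small} there is a nondecreasing function $b(t)$ with bounded derivatives such that $0\le b\le\mathsf d_0$, and $b'\ge C_1\|\p\mathbf a\|_{L^\infty}$ on $I$. Set $q=\Lambda\,\chi(\mathsf d_j+b(t))$ and $Q=\Op q$. Then
\[
\{\chi(\mathsf d_j+b),\xi\}=\chi'\cdot\big(\p_{\delta,\eta}\mathsf d_j\cdot\p_{t,x}\xi-b'\,\p_\delta\xi\big)\ge0,
\]
so $q\{q,\xi\}\ge-Cq^2$. Moreover $[Q,\Omega^{\rm in}]=\Op\{q,\xi\}$ up to an operator of norm at most $C_K\gamma$. The Fefferman--Phong inequality gives
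\[
\Re\big([Q,\Omega^{\rm in}]w,Qw\big)\ge-C_K\big(\|Qw\|^2+\|w\|^2+\gamma\|w\|\|Qw\|\big).
\]
Now multiply the equation
\[
(\p_z-\Omega^{\rm in})Qw=QF-Q\mathcal Rv+[Q,\Omega^{\rm in}]w
\]
by $\overline{Qw}$ and integrate. For large $\gamma$ we obtain
\begin{equation}\label{incident}
|Qw|^2\le C_K\big(\gamma^{-1}\|\Lambda F\|^2+N^2\big)\le C_K\gamma^2E^2 .
\end{equation}

\smallskip
\emph{Step 4. The boundary equation near a zero.} Let $\mathcal M$ be the principal symbol of $B$ plus $\operatorname{diag}(\orad_+,\orad_-,0)$. Up to terms of order zero in $V$, the boundary condition reads
\[
(\Op\mathcal M)V=G-(w_+,w_-,0)^\top .
\]
Apply $\Op(\Lambda^{-1}\Xi_j\operatorname{adj}\mathcal M)$ and put $\Delta=\Lambda^{-2}\det\mathcal M$. Since $q=\Lambda$ near the support of $\Xi_j$, \eqref{incident} yields
\[
|(\Op\Delta)\Lambda\Xi_jV|\le C_K\big(|\Lambda G|+|Qw|+N\big)\le C_K\gamma E .
\]
For $\gamma=0$ all entries of $\mathcal M$ are purely imaginary, and hence so is $\Delta$. Since $\zeta_j$ is a simple zero, $\Re\Delta$ has a fixed sign in the cone and $|\Re\Delta|\ge\gamma/C$. The sharp G\aa rding inequality gives $|\Lambda\Xi_jV|\le C_KE$. Together with \eqref{away} and \eqref{energy}, this proves the proposition once $\varkappa$ and $\delta_0$ are small.
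\end{proof}

\begin{Lemma}\label{solv}
After decreasing $\delta_0$, suppose in addition that all coefficients are smooth with bounded derivatives and equal the planar ones for large $|t|$, and that $e_\pm$ vanishes for large $z$. For $(F,G)\in H^\infty$ with bounded support in $t$, problem \eqref{lin} has a unique solution that lies in $e^{\gamma t}H^\infty$ for all $\gamma\ge1$. If the data vanish for $t<t_0$, so does the solution.
\end{Lemma}

\begin{proof}
By Green's formula the adjoint problem has the form \eqref{lin}, except that the terms $e_\pm\varphi$ are replaced by $\sum_\pm\int e_\pm v_\pm\,dz$ in the third boundary row. This term is absorbed in the same way. The planar problem is self-adjoint, and it is invariant under $(t,x,\varphi)\to-(t,x,\varphi)$ up to the sign of the third row. So \eqref{basic} holds for the adjoint, with weight $e^{\gamma t}$.

Conjugation by $\Lambda^{-m}$ changes only lower order terms. The Hahn--Banach theorem therefore gives, for each $m$ and some large $\gamma$, a solution with $m$ tangential derivatives. Its normal derivatives are recovered from the equation.

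This solution solves the planar problem with data of bounded support in $t$. The Fourier--Laplace solution formula for the planar problem is holomorphic and polynomially bounded in $\Re\tau\ge1$, because $\Re\omega_\pm\ge\gamma$ and $|\det\mathring{\mathcal M}|\ge\gamma\Lambda^2/C$. So, after the loss of a fixed number of derivatives, the solution lies in the weighted spaces for all $\gamma\ge1$. By \eqref{basic} it is unique, and thus independent of $m$. The last statement follows by letting $\gamma\to\infty$ in \eqref{basic}.
\end{proof}

\section{Removal of Exponentially Small Errors}\label{sec_corr}

Put $\alpha_0=1-\frac1{n+5}$ and fix $\alpha\in(\alpha_0,1)$. We call a family of functions \emph{negligible} if for every $m$ its $H^m$ norm is at most $C_m\exp(-c_m\eps^{-\alpha})$, with $c_m>0$. By interpolation, it is enough to have such a bound in $L^2$ and a bound polynomial in $1/\eps$ in each $H^m$.

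\begin{Proposition}\label{correct}
Let $\cU$ be defined for $0\le t\le t_1$, where $1\le t_1\le1/\eps$, and satisfy
\begin{equation}\label{back}
\|\p\psi_\pm\|_{C^m}+\|f\|_{C^m}\le C_m\eps\qquad\text{for all }m.
\end{equation}
Let $R$ be negligible and vanish to infinite order at $t=0$. For small $\eps$ there is a negligible $\cV$, vanishing to infinite order at $t=0$, such that
\[
\cF(\cU+\cV)=\cF(\cU)-R .
\]
The same holds with $t=t_1$ in place of $t=0$.
\end{Proposition}

\begin{proof}
The last statement follows from the symmetry $(t,x,\Phi)\to-(t,x,\Phi)$. Extend $\cU$ to all $t$, keeping \eqref{back}. We work with $H^\infty$ functions on $t<t_1$ that vanish for $t<0$. Let $\|\cdot\|_m$ be the sum of the $H^m$ norms of the interior and boundary components. The symbol $\mathsf C_m$ denotes constants of the form $\exp(C_m\eps^{-\alpha_0})$.

\smallskip
\emph{Step 1. There is $r$ such that, for $\|\cV\|_r\le\eps$, the operator $\cF'(\cU+\cV)$ has a right inverse $L$ with}
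\begin{equation}\label{tame}
\|LH\|_m\le\mathsf C_m\big(\|H\|_{m+r}+\|\cV\|_{m+r}\|H\|_r\big)\qquad\text{for all }m\ge0.
\end{equation}
Let $\mathbf c$ be the difference between all the coefficients of \eqref{lin} and their planar values. If $r\ge n+8$, then $\|\mathbf c\|_{C^{n+2}}\le C\eps$ with $C$ independent of $r$, and $\|\mathbf c\|_{C^m}\le C_m(1+\|\cV\|_{m+6})$.

Multiply $\mathbf c$ by a cutoff in time adapted to an interval of length $\delta_1/\eps$, and pass to the variables $\eps^{1-\alpha_0}(t,x,z)$. In these variables $\|\mathbf c\|_{C^{n+2}}\le C\eps^{1/(n+5)}$, and $|I|\,\|\p\mathbf a\|_{L^\infty}\le C\delta_1$. So Proposition \ref{linest} and Lemma \ref{solv} apply for a fixed small $\delta_1$.

Let $N_m$ be the quantity $N$ for the vector of tangential derivatives of order $m$ of the solution. This vector solves a system of the form \eqref{lin}, in which we count as lower order terms the commutator terms where exactly one derivative falls on a principal coefficient. The other commutator terms contribute to the right side of \eqref{basic} at most
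\[
\frac{C_m}\gamma\sum_{j=2}^{m+1}\|\mathbf c\|_{C^j}N_{m+2-j}\le\frac{C_m}\gamma\big(\|\mathbf c\|_{C^2}N_m+\|\mathbf c\|_{C^{m+2}}N_0\big).
\]
The first term is absorbed for some $\gamma=\gamma_m$ independent of $\eps$ and $\cV$. Normal derivatives are estimated from the equation. In the new variables the total time is at most $C\eps^{-\alpha_0}$, so removing the weight costs a factor $\mathsf C_m$. This proves \eqref{tame} for the problem with truncated coefficients.

Finally, divide $[0,t_1]$ into a bounded number of intervals of length at most $\delta_1/\eps$. Solve the truncated problem whose coefficients are correct on the first interval. By causality the resulting error vanishes up to the end of that interval. Repeat with this error on the second interval, and so on. A composition of boundedly many tame estimates is tame, so \eqref{tame} holds with a larger $r$.

\smallskip
\emph{Step 2. Iteration.} Let $S_\theta$ be convolution at scale $1/\theta$ with a Schwartz kernel which is supported in $\{t\ge0,\ z\le0\}$, has integral one, and has vanishing higher moments. On the front we use the analogous kernel in $(t,x)$. These operators preserve vanishing in the past and satisfy the usual smoothing inequalities.

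Choose $\theta_0=\exp(c\eps^{-\alpha})$, with $c>0$ so small that $\|R\|_r\le\theta_0^{-10r}$. Put $\theta_{j+1}=\theta_j^{3/2}$ and $\cV_0=0$, and use Moser's scheme
\[
H_j=\cF(\cU)-R-\cF(\cU+\cV_j),\qquad W_j=L(\cV_j)H_j,\qquad \cV_{j+1}=\cV_j+S_{\theta_j}W_j .
\]
We claim that $\|H_j\|_r\le\theta_j^{-10r}$ and $\|\cV_j\|_{2r}\le\eps$. Assume this up to $j$. Then $\|W_j\|_0\le\mathsf C_0\theta_j^{-10r}$, so $\|S_{\theta_j}W_j\|_{2r}\le\mathsf C_0\theta_j^{-8r}$. Summing these bounds gives the second claim for $j+1$.

Let $B_j=1+\|\cV_j\|_{m+2r}$. The Moser inequalities and \eqref{tame} give $\|W_j\|_m\le\mathsf C_mB_j$ and $B_{j+1}\le\mathsf C_m\theta_j^{2r}B_j$. Since $\prod_{i<j}\theta_i\le\theta_j^2$, we find
\begin{equation}\label{high}
\|W_j\|_m\le\mathsf C_m^{\,j+1}\theta_j^{4r}.
\end{equation}
Because $\alpha>\alpha_0$, for $m=23r$ and small $\eps$ this is at most $\theta_j^{5r}$. Taylor's formula now gives
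\[
\|H_{j+1}\|_r\le C\|(1-S_{\theta_j})W_j\|_{2r}+C\|S_{\theta_j}W_j\|_{2r}^2\le\mathsf C_0\theta_j^{-16r}\le\theta_{j+1}^{-10r},
\]
which proves the claim.

Interpolating between the bound for $\|W_j\|_0$ and \eqref{high} gives $\|W_j\|_m\le\mathsf C_{2m}^{\,j+1}\theta_j^{-3r}$ for every $m$. Hence $\cV_j$ converges in $H^\infty$ to a negligible solution.
\end{proof}

\section{Excitation of a Kink Mode}\label{sec_app}

In this section ``Gevrey'' means Gevrey of order $1/\alpha$. This class contains cutoff functions, and it is closed under products, composition and the implicit function theorem \cite{Ko}. We take $g$ in \eqref{profile} to be Gevrey and extend it periodically. Put $Z=\eps z$.

We write $O_G(\eps^j)$ for $\eps^j$ times a function which is supported in a fixed bounded interval of $T$, and which is bounded in the Gevrey class in $(T,x)$, uniformly in $z$ and $\eps$, together with each of its $z$-derivatives.

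\subsection{Periodic kink modes}
Consider the convex set
\[
\mathcal O=\{(T,Z):\ |T|<3,\ |Z|<5,\ T-\beta_+Z<1,\ T-\beta_-Z<1\}.
\]

\begin{Lemma}\label{family}
For $0\le\lambda\le1$ there are periodic kink modes with $\sigma_0=\eps\lambda g+\sigma_*$, where $\sigma_*=O(\eps^2)$ is constant, of the form
\[
\Phi^\pm=\mathring\Phi^\pm+\eps A_\pm(\eps,\lambda,T,Y,\vartheta),\qquad f=\eps A_0(\eps,\lambda,T,x).
\]
For $(T,\pm Y)$ in a given compact subset of $\mathcal O$ and small $|\eps|$, the functions $A_\pm$ and $A_0$ are Gevrey in all variables and $1$-periodic in the last one. They vanish for $\lambda=0$. For $\lambda=1$, Proposition \ref{corner} applies.
\end{Lemma}

\begin{proof}
Take the integral curve through the point of $\mathcal S$ with $\ell=0$, $\theta=\theta_*$, $\bw=(\sigma_*,0)$, $q_+=1/\sin\mu_*$ and $q_-=-1/\cos\mu_*$. We require that the front be periodic and that the circulations keep their planar values:
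\[
\int_0^1\tan\theta\,da=0,\qquad \int_0^1\bu^\pm\cdot(1,\tan\theta)\,da=\mathring u_\pm .
\]
For $\eps\lambda=0$ the integrals equal $\tan\theta_*$ and $\sigma_*+q_\pm/\cos\theta_*$. By \eqref{nondeg}, their Jacobian with respect to $(\theta_*,\sigma_*,\mu_*)$ is invertible at the planar point. Their derivative in $\eps\lambda$ vanishes there, since $\int g=0$. So the three conditions determine $(\theta_*,\sigma_*,\mu_*)$ as analytic functions of $\eps\lambda$, within $O(\eps^2)$ of the planar values.

By \eqref{profile}, $1+\lambda g'(a)(T\mp\beta_\pm Y)>0$ for $(T,\pm Y)\in\mathcal O$. So \eqref{slow} defines $a$ as a Gevrey function of $(\eps,\lambda,T,Y,\vartheta)$, even slightly beyond the sheet. In the same way $x=X_1(t,a)$ can be solved for $a$, and $f=X_2$ has the stated form because $w_2=O(\eps^2)$.

By \eqref{polar} the flow is irrotational. Hence the form $\bu\cdot(dx,dy)-\mathcal H\,dt$ is closed, where $\mathcal H=\frac12|\bu|^2+\int_0^\ell c^2d\ell$. At the planar point $(\bu^\pm)'$ is parallel to $\nabla\vartheta$, and $\mathcal H'=(1-q_\pm^2s_\pm^2)\ell'=0$. The difference between this form and $d\mathring\Phi^\pm$ is therefore
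\[
O(\eps)\,d\vartheta+O(\eps^2)\,dt+O(\eps^2)\,dy,
\]
that is, $\eps$ times a Gevrey form in $(T,Y,\vartheta)$. It has no period in $\vartheta$, by the condition on the circulation. Its primitive vanishing at the origin is $\eps A_\pm$.
\end{proof}

\subsection{Modulation of the amplitude}
Put $\beta'=0$ if $\beta_*=0$, and otherwise fix $\beta'\in(-\beta_+,\beta_*)$. Let $T_0>0$ be small; it will be chosen in terms of $M$ only. The set
\[
\mathcal K=\{T\ge0,\ 0\le Z\le2,\ T+\beta'Z\le1\}\setminus\{T>1-T_0,\ Z<T_0\}
\]
is a compact subset of $\mathcal O$. Take Gevrey cutoffs $\chi_1$ and $\chi_2$, supported in $\mathcal O\cap\{T<2\}$, with $\chi_2=1$ near $\mathcal K$ and $\chi_1=1$ near the support of $\chi_2$. Let $\lambda(\cdot)$ be a Gevrey function with values in $[0,1]$, equal to $0$ below $1/8$ and to $1$ above $1/4$. Define $\cU^0$ by
\begin{align*}
f^0&=\eps\chi_1(T,0)\,A_0\big(\eps,\lambda(T),T,x\big),\\
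\psi_\pm^0&=\eps\chi_1(T,Z)\,A_\pm\big(\eps,\lambda(T-Z/\cos\mu_\pm),T,Y,\vartheta\big),
\end{align*}
where $y=\pm z+\chi_0f^0$. Then $\cU^0=O_G(\eps)$, and $\psi^0_\pm=0$ for $Z\ge2$ and for $T\le1/8$.

\begin{Lemma}\label{errors}
(1) The function $R_\pm=\chi_2\,\cN_\pm(\cU^0)$ is $O_G(\eps^3)$. It is supported where $1/8\le T-Z/\cos\mu_\pm\le1/4$.

(2) There are functions $d_\pm^0(t,x)=O_G(\eps)$ and $d_\pm^1(t,x)$, vanishing for $T\ge1/4$, with the following properties. The triple $(\p_td^0_\pm,\p_xd^0_\pm,d^1_\pm)$ is $O_G(\eps^2)$ and vanishes for $-1\le T\le1/8$. If $(d_\pm,\p_zd_\pm)=(d_\pm^0,d_\pm^1)$ at $z=0$, then $(\psi^0_\pm+d_\pm,f^0)$ satisfies \eqref{potbc} for $0\le T\le1-T_0$.
\end{Lemma}

\begin{proof}
(1) For constant $\lambda$ the equation holds exactly, so only terms containing derivatives of $\lambda$ remain. They change the first derivatives of $\Phi$ by $O_G(\eps^2)$, and the second derivatives by
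\[
\eps A_{\lambda\vartheta}\,(d\lambda\otimes d\vartheta+d\vartheta\otimes d\lambda)+O_G(\eps^3).
\]
Hence $\cN_\pm=2\eps A_{\lambda\vartheta}\,\mathcal G(d\lambda,d\vartheta)+O_G(\eps^3)$ on the support of $\chi_2$, where
\[
\mathcal G(\xi,\xi')=\xi_x\xi_x'+\xi_y\xi_y'-(\xi_t+\mathring u_\pm\xi_x)(\xi_t'+\mathring u_\pm\xi_x').
\]
Now $d\lambda=\eps\lambda'\,(1,0,\mp1/\cos\mu_\pm)+O_G(\eps^2)$ and $d\vartheta=(0,1,-\cot\mu_\pm)$. The leading term of $\mathcal G(d\lambda,d\vartheta)$ is $\eps\lambda'(\pm1/\sin\mu_\pm-\mathring u_\pm)=0$.

(2) Let $\phi^\pm$ be the trace of $\Phi^\pm$ on the front. Put $\Gamma=\phi^+-\phi^-$ and $S=(\phi^++\phi^-)/2$. Conditions \eqref{potbc} are equivalent to
\begin{equation}\label{BR}
\Phi_y^\pm=\frac{f_t+f_x\phi_x^\pm}{1+f_x^2},\qquad
\Gamma_t+H\,(S_x-f_tf_x)=0,\qquad\text{where } H=\frac{\Gamma_x}{1+f_x^2}.
\end{equation}
For $\cU^0$ and $T\le1-T_0$, these hold up to errors $O_G(\eps^2)$ supported in $1/8\le T\le1/4$, and $H=2M+O_G(\eps)$. Let $r_0$ be the error in the second equation, extended by zero.

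We remove it by adding $\Gamma_1(t)$ to $\Gamma$ and $S_1(t,x)$ to $S$, where
\[
\Gamma_1'=-\frac{\int_\TT r_0H^{-1}dx}{\int_\TT H^{-1}dx},\qquad \p_xS_1=-\frac{r_0+\Gamma_1'}H,\qquad \int_\TT S_1\,dx=0,
\]
and $\Gamma_1=0$ for $T\ge1/4$. For $T\le1/8$, $\Gamma_1$ is a constant of size $O(\eps)$, and we cut it off between $T=-2$ and $T=-1$. Put $d^0_\pm=S_1\pm\Gamma_1/2$. Define $d^1_\pm$ by the first equation of \eqref{BR} for $1/8\le T\le1/4$, and by zero elsewhere.
\end{proof}

\subsection{The lateral Cauchy problem}

\begin{Proposition}\label{lateral}
There are $K_0\ge1/\cos\mu_\pm$, depending only on $M$, and smooth functions $d_\pm$ on $0\le Z\le5$, with the following properties.

(1) $|d_\pm|\le C\eps$, and $\|\p d_\pm\|_{C^m}\le C_m\eps^2$ for all $m$.

(2) The functions
\[
\cN_\pm(\psi^0+d,f^0)-\cN_\pm(\cU^0)+R_\pm,\qquad (d_\pm-d_\pm^0,\ \p_zd_\pm-d_\pm^1)|_{z=0}
\]
are negligible.

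(3) $\p d_\pm$ is negligible on compact subsets of $\{-1+K_0Z<T<\frac18-K_0Z\}$, and $d_\pm$ is negligible on compact subsets of $\{T>\frac14+K_0Z\}$.
\end{Proposition}

\begin{proof}
We drop the sign, and let $i,j$ run over $\{t,x\}$. After division by the coefficient of $d_{zz}$, the equation $\cN(\psi^0+d,f^0)=\cN(\cU^0)-R$ becomes
\begin{equation}\label{side}
d_{zz}=-2a^i\p_id_z+r^{ij}\p_i\p_jd+h\cdot\p d-(1+h_0)R .
\end{equation}
The planar value of the quadratic form $r$ is $\mathring r(\delta,\eta)=(\delta+\mathring u\eta)^2-\eta^2$. The coefficients $a$, $r-\mathring r$, $h$ and $h_0$ are analytic functions, vanishing at the origin, of $\p d$ and of the first and second derivatives of $\psi^0$ and $\chi_0f^0$.

Recall that $|\mathring u|>1$ and $\eta\in2\pi\mathbb Z$. So for a small $c_0=c_0(M)$,
\begin{equation}\label{coer}
\mathring r(\delta,\eta)\ge(\delta^2+\eta^2)/C\qquad\text{whenever }|\delta|\le c_0 .
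\end{equation}
Let $\Pi$ be the Fourier projection onto $\{|\delta|\le c_0,\ |\eta|\le1/\eps\}$. We apply $\Pi$ to the right side of \eqref{side} and to the data $(d^0,d^1)$. This gives an ordinary differential equation in $z$ with values in $\Pi L^2$, and we let $d$ be its solution.

\smallskip
\emph{Step 1. Gevrey bounds.} We use a norm with a decreasing radius, as in \cite{LO}. Let $\xi=(\delta/\eps,\eta)$ be dual to $(T,x)$. For $0<\varrho\le1$ set
\[
\mathsf G(\xi)=\langle\xi\rangle^4e^{\varrho\langle\xi\rangle^\alpha},\qquad \|u\|_\varrho=\|\mathsf G(D)u\|_{L^2(dT\,dx)} .
\]
This is an algebra norm, uniformly in $\varrho$. The quantity $|\mathsf G(\xi)-\mathsf G(\xi')|\,|\xi'|$ is at most
\[
\begin{cases}
C|\xi-\xi'|\,e^{\varrho\langle\xi-\xi'\rangle^\alpha}\big(1+\varrho\langle\xi'\rangle^\alpha\big)\mathsf G(\xi'),&\text{if }|\xi-\xi'|\le\langle\xi'\rangle/2,\\
C\,\mathsf G(\xi-\xi')\,\langle\xi'\rangle e^{\varrho\langle\xi'\rangle^\alpha},&\text{otherwise}.
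\end{cases}
\]
By Young's inequality,
\begin{equation}\label{comm}
\big|\big([\mathsf G,a]\p_iu,\mathsf G\tilde u\big)\big|\le C\|a\|_\varrho\Big(\|u\|_\varrho\|\tilde u\|_\varrho+\varrho\,\|\langle D\rangle^{\alpha/2}u\|_\varrho\|\langle D\rangle^{\alpha/2}\tilde u\|_\varrho\Big).
\end{equation}

Choose $\varrho_0$ so small that each given function of class $O_G(\eps^l)$ in the equation or the data is $O(\eps^l)$ in $\|\cdot\|_{\varrho_0}$. Put $\varrho=\varrho_0e^{-C_1Z}$. As long as $\|\p d\|_\varrho\le\eps$, the coefficients $a$, $r-\mathring r$, $h$, $h_0$ are $O(\eps)$ in $\|\cdot\|_\varrho$, and the equation gives $\p_zr=O(\eps)$ in $L^\infty$. Let
\[
W=\mathsf G\,\p d,\qquad \mathcal E=\iint\big(W_z^2+r^{ij}W_iW_j\big)\,dT\,dx,
\]
where $W_t$, $W_x$, $W_z$ are the components of $W$. By \eqref{coer}, $\mathcal E\simeq\|W\|_{L^2}^2$.

When we differentiate $\mathcal E$, the projection $\Pi$ drops out because $\Pi W=W$. The principal terms cancel after integration by parts, up to the commutators \eqref{comm}. The terms containing $d\varrho/dz$ have a good sign, by \eqref{coer} and because multiplication by $r-\mathring r$ has norm $O(\eps)$ on $H^{\alpha/2}$. Thus
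\[
\frac{d\mathcal E}{dz}\le C\eps\,\mathcal E+C\eps^3\mathcal E^{1/2}+\eps\varrho\,(C-C_1/C)\,\|\langle D\rangle^{\alpha/2}W\|_{L^2}^2 .
\]
We take $C_1=C^2$. Since $\mathcal E(0)\le C\eps^4$, Gronwall's lemma gives $\|\p d\|_\varrho\le C\eps^2$. For small $\eps$ the solution therefore exists up to $Z=5$.

Higher $z$-derivatives are bounded through the equation, and $d$ itself by integration in $z$. This proves (1). The radius $\varrho$ is bounded below independently of $\eps$, and $|\xi|\ge c_0/\eps$ on the support of $1-\Pi$. This proves (2).

\smallskip
\emph{Step 2. Localization.} Let $\varpi(t)=\exp(-|c_0t|^\alpha)$. Choose a kernel $k_1$ with $\int|k_1|e^{|t|^\alpha}dt<\infty$ whose Fourier transform equals $i\delta$ on $[-1,1]$. A compactly supported Fourier transform of Gevrey order less than $1/\alpha$ will do. If $u=\Pi u$, then $\p_tu=c_0^2k_1(c_0\,\cdot)*u$. Since $\varpi(t)\le\varpi(t')/\varpi(t-t')$, we obtain for every $t_0$
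\begin{equation}\label{bern}
\iint\varpi(t-t_0)\,u_t^2\,dt\,dx\le Cc_0^2\iint\varpi(t-t_0)\,u^2\,dt\,dx .
\end{equation}

Let $\mathfrak e=d_z^2+r^{ij}\p_id\,\p_jd$. Its planar part is $d_z^2+d_t^2+2\mathring u\,d_td_x+(\mathring u^2-1)d_x^2$. In the integral of $d_td_x$ over $\TT$ we may replace $d$ by $d-\int_\TT d\,dx$. Apply \eqref{bern} and Poincar\'e's inequality to this function. For $c_0$ and $\eps$ small we find
\begin{equation}\label{loccoer}
\iint\varpi(t-t_0)\,\mathfrak e\ge c_1\iint\varpi(t-t_0)\,|\p d|^2,\qquad c_1=c_1(M)>0 .
\end{equation}
By Step 1, $d$ solves \eqref{side} up to a negligible error $R'$. Multiplying by $2d_z$ gives
\[
\p_z\mathfrak e+\p_t\mathfrak q+\p_x\mathfrak q'=O(\eps)|\p d|^2+O\big(|R|+|R'|\big)|\p d|,\qquad |\mathfrak q|\le C_2(M)|\p d|^2 .
\]

Take $K_0\ge\max(C_2/c_1,1/\cos\mu_\pm)$. Let $[T_1,T_2]$ be contained in $(-1,\frac18)$ or in $(\frac14,\infty)$. As long as the limits are in the right order, set
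\[
w(t,z)=\int_{T_1/\eps+K_0z}^{T_2/\eps-K_0z}\varpi(t-t_0)\,dt_0 .
\]
By \eqref{loccoer}, $\iint(w_z\mathfrak e+w_t\mathfrak q)\le0$ and $\iint w\,\mathfrak e\ge c_1\iint w|\p d|^2$. By Lemma \ref{errors}, $w\le C\exp(-\eps^{-\alpha}/C)$ on the support of $R$, and at $z=0$ on the support of $(\p_td^0,\p_xd^0,d^1)$. Gronwall's lemma gives
\[
\iint w|\p d|^2\,dt\,dx\le C\exp(-\eps^{-\alpha}/C).
\]
The weight $w$ is bounded below on compact subsets of $\{T_1+K_0Z<T<T_2-K_0Z\}$. This proves (3) for $\p d$. Since $d^0=0$ for $T\ge1/4$, integration in $z$ gives the statement for $d$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec_proof}

Away from the sheet we use the following consequence of the classical energy estimate. Let $\cU$ satisfy \eqref{back} for $0\le T\le1$. Let $R$ and all its derivatives be $O(\eps^{5/2})$ in $L^\infty_tL^2_{x,z}$. Then the problem
\begin{equation}\label{cauchy}
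\cN_\pm(\psi+v,f)=\cN_\pm(\psi,f)-R,\qquad v=v_t=0\ \text{ at }t=t_0,
\end{equation}
can be solved forward or backward in time, and
\[
\sup_t\|\p v\|_{H^m}\le C_m\eps^{-1}\sup_t\|R\|_{H^m},\qquad m\ge3 .
\]
Indeed, the growth rate in Gronwall's lemma is $O(\eps)$ as long as $\|\p v\|_{H^3}\le\eps$. The support of $v$ spreads in $z$ with speed less than $2$, and we use \eqref{cauchy} only when it stays away from $z\le1$.

Fix $Z_0=1/(8K_0)$ and $T_0=Z_0/20$.

\smallskip
\emph{Step 1. The approximate solution.} Let $\chi_3(T,Z)$ have compact support in $\{T>\frac14+K_0Z\}$ and equal $1$ on $\{\frac12\le T\le1,\ 0\le Z\le Z_0\}$. Let $\chi_4(Z)$ equal $1$ for $Z\le4$ and $0$ for $Z\ge5$. Put
\[
\cU^1=\big(\psi_\pm^0+\chi_4(1-\chi_3)d_\pm,\ f^0\big).
\]
By Proposition \ref{lateral}, $\cU^1$ satisfies \eqref{back}, and for $0\le T\le1$
\[
\cN_\pm(\cU^1)=(1-\chi_2)\cN_\pm(\cU^0)+R_\pm^{\rm far}+R_\pm^{\rm neg}.
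\]
The first term vanishes on $\mathcal K\cup\{Z\ge2\}$, and we leave it in place. The term $R^{\rm far}_\pm$ comes from $\chi_4$. It is supported in $4\le Z\le5$ and is $O(\eps^3)$ in every $C^m$. The term $R_\pm^{\rm neg}$ is negligible and vanishes for $T\ge\frac12$, $Z\le Z_0$. By Lemma \ref{errors}, the error in the boundary conditions for $T\le1-T_0$ is negligible and vanishes for $T\ge\frac12$.

\smallskip
\emph{Step 2. Three corrections.} First, remove $R^{\rm far}_\pm$ by solving \eqref{cauchy} forward from $T=0$. The derivatives of the correction are $O(\eps^{3/2})$, and it is supported in $2\le Z\le7$. It does not change the initial data.

Second, solve \eqref{cauchy} with $R=R^{\rm neg}_\pm$ backward from $T=1$ to $T=1-4T_0$. The solution is negligible and is supported in $12T_0\le Z\le7$. We add it after multiplying by a cutoff in $T$ which equals $1$ for $T\ge1-3T_0$ and $0$ for $T\le1-4T_0$. The remaining negligible errors, in the interior and on the boundary, now vanish for $T\ge1-3T_0$.

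Third, remove these errors by Proposition \ref{correct}, applied backward from $T=1-3T_0$ to $T=0$. We extend this correction by zero to later times. By finite speed of propagation it vanishes for $Z\ge9$.

The resulting $\cU$ solves \eqref{pot} on $\mathcal K\cup\{Z\ge2,\ 0\le T\le1\}$, and solves \eqref{potbc} for $0\le T\le1-T_0$. It equals $\cU^0$ for $T\ge1-3T_0$, $Z\le12T_0$. Near the points of $\mathcal K$ in this last region, $\cU^0$ is the exact kink mode of Lemma \ref{family} with $\lambda=1$. We may therefore replace the flow by this kink mode in the box $\{T>1-T_0,\ Z<T_0\}$.

Since $|y-f|=(1+O(\eps))z$, we obtain a vortex sheet in $\mathcal D(1/\eps,\beta_*)$. It forms a corner of size $\eps$ by Proposition \ref{corner}. This proves (2).

At $t=0$ we have $\cU^0=0$. So the front is negligible there, and $\p\psi_\pm=\p(\chi_4d_\pm)$ up to a negligible term. Parts (1) and (3) of Proposition \ref{lateral} now give statement (1), with $c_*=1/(16K_0)$.

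\smallskip
\emph{Step 3. Uniqueness.} Suppose that a vortex sheet with the same data is smooth on $[0,1/\eps]\times\TT\times\R$. Its front is material, so it remains irrotational on each side. It thus solves \eqref{pot}--\eqref{potbc} with the same initial potentials. We show that it agrees with our solution in $\mathcal D(1/\eps,\beta_*)$, which contradicts the presence of the corner.

Suppose the two agree in this region up to a time $t_0<1/\eps$. The upper boundary of the region is spacelike, because $\beta_*<1$. By uniqueness for the wave equation, they still agree for a short time outside a thin layer around our front $f$. Flatten a nearby front $\tilde f$ by
\[
y=\pm z+f+\chi_0(z/z_0)(\tilde f-f),
\]
with $z_0$ small. In these variables the difference $\cV$ of the two solutions, extended by zero, is smooth and vanishes for $t\le t_0$. It satisfies $\cF(\cU+\cV)=\cF(\cU)$, where $\cU$ is a smooth extension of our solution with $\p\psi_\pm=O(\eps)$.

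The linearization has the form \eqref{lin} with $\|\mathbf a\|_{L^\infty}=O(\eps)$. After a dilation of the variables and a cutoff in time, it satisfies \eqref{small}. Take norms over $t<t_0+h$. By \eqref{basic}, Lemma \ref{solv}, Taylor's formula and interpolation,
\[
\|\cV\|_0\le C\|\cF'(\cU)\cV\|_1\le C\|\cV\|_5^2\le C\|\cV\|_0\|\cV\|_{10},
\]
with $C$ independent of small $h$. Since $\|\cV\|_{10}\to0$ as $h\to0$, we get $\cV=0$ for small $h$. Hence the solutions agree for all $t<1/\eps$. This proves (3) and completes the proof of Theorem \ref{thm2}. \qed

\end{document}
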